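# Extensions between tempered and arbitrary irreducible representations of p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Opdam and Solleveld computed the Ext groups between two irreducible tempered representations of a reductive p-adic group or an affine Hecke algebra. We remove the temperedness hypothesis from one of the two representations. At the cuspidal support of a discrete series representation we remove it from both, by proving that the category is Koszul. There is no restriction on the local field or on the positive Hecke parameters.

## 1. Introduction

Let $G$ be the group of rational points of a connected reductive group over a non-archimedean local field. Ext groups are taken in the category of smooth complex representations. A representation of finite length is called tempered if all its composition factors are tempered.

### Previous results

Let $\xi$ be a discrete series representation of a Levi subgroup. The constituents $\pi(\xi,\rho)$ of its parabolic induction are indexed by the irreducible representations $\rho$ of a twisted group algebra of the R-group $\mathfrak R_\xi$. Opdam and Solleveld [OS3] construct a real representation $E_\xi$ of $\mathfrak R_\xi$ and prove

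$$\operatorname{Ext}^n(\pi(\xi,\rho),\pi(\xi,\rho'))\cong\big(\operatorname{Hom}(\rho',\rho)\otimes\textstyle\bigwedge^nE_\xi^*\big)^{\mathfrak R_\xi}.\tag{1}$$

There are no extensions between constituents attached to non-associate $\xi$. The same holds for affine Hecke algebras with positive parameters. The discrete series case is due to Meyer [Me] and Opdam–Solleveld [OS1]; see also Chan [Ch1].

Beyond the tempered case, the best results I know are the following.

- Dat [Da] and Orlik [Or] treat generalized Steinberg representations.
- Chan [Ch2] relates $\operatorname{Ext}^1$ to filtrations of standard modules.
- Kato [Ka] describes projective resolutions of standard modules of geometric extension algebras, under purity hypotheses.
- Chen [Che] treats one-K-type modules.
- Chan and Zhou [CZ] treat a Speh module against a module of Arthur type, in type A.

The introduction of [OS3] asks for an extension to non-tempered representations, and suggests that a version of Kazhdan–Lusztig polynomials will be needed.

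### New results

For irreducible $L$ and irreducible tempered $\tau$, let $a_{\tau,L}\in\mathbb Z$ be the coefficient of $\tau$ when the class of $L$ is expanded in the basis of standard representations.

**Theorem A.** *Let $L$ be any irreducible representation of $G$. There are polynomials $Q_{\tau,L}(v)=\sum_qQ^q_{\tau,L}v^q\in\mathbb N[v]$, indexed by the irreducible tempered $\tau$ with the same cuspidal support as $L$, with the following properties.*

*(a) For all tempered $V$ of finite length, naturally in $V$,*
$$\operatorname{Ext}^n(V,L)\cong\bigoplus_{\tau,q}\operatorname{Ext}^{n-q}(V,\tau)^{\oplus Q^q_{\tau,L}}.$$

*(b) $Q_{\tau,L}(-v)$ is the $(L,\tau)$ entry of $K(v)^{-1}$. Here $K(v)$ is the unitriangular matrix of graded decomposition numbers of the Langlands classification, defined in §6.2.*

*(c) All exponents in $Q_{\tau,L}$ have the same parity, and $Q_{\tau,L}(-1)=a_{\tau,L}$. Hence $Q_{\tau,L}(1)=|a_{\tau,L}|$.*

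Put $Q_{\tau,L}=0$ when the cuspidal supports differ. Then (a) and (1) give

$$\sum_n\dim\operatorname{Ext}^n(\pi(\xi,\rho),L)\,v^n=\frac1{|\mathfrak R_\xi|}\sum_{g\in\mathfrak R_\xi}\det(1+vg\mid E_\xi)\operatorname{tr}\rho(g)\sum_{\rho'}\overline{\operatorname{tr}\rho'(g)}\;Q_{\pi(\xi,\rho'),L}(v).\tag{2}$$

For tempered $L$ this reduces to (1). At $v=1$ it gives the total dimension of $\operatorname{Ext}^*$ from the R-group and the ordinary character formula of $L$ alone. Taking contragredients gives $\operatorname{Ext}^n(L,V)$ as well.

**Theorem B.** *Suppose that $G$ has compact centre, and fix the cuspidal support of a discrete series representation.*

*(a) The category of finite length representations with this cuspidal support is equivalent to the category of finite-dimensional nilpotent modules over a Koszul algebra.*

*(b) Let $C(v)$ be its graded Cartan matrix (§4). For any two irreducible $L,L'$ in this category,*
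$$\sum_n\dim\operatorname{Ext}^n(L,L')\,v^n=\big(C(-v)^{-1}\big)_{L,L'}.$$

*(c) These Ext groups live in degrees of a single parity, so the Euler–Poincaré pairing has no cancellation:*
$$\sum_n\dim\operatorname{Ext}^n(L,L')=|EP(L,L')|.$$
*In particular $\operatorname{Ext}^{\rm odd}(L,L)=0$ and $EP(L,L)>0$ for every such $L$.*

Both theorems also hold for affine Hecke algebras with arbitrary positive parameters, with "central character" in place of "cuspidal support". They do not cover two non-tempered representations whose cuspidal support is not that of a discrete series.

The proof uses a positive grading. Positivity bounds the degrees in a minimal resolution from below, and duality bounds them from above. For projective tempered modules the two bounds coincide, because discrete series have residual central characters.

## 2. Graded Hecke algebras: two quoted facts

We fix the following data:

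- a Euclidean space $\mathfrak a$ of dimension $r$, with algebra $S$ of complex polynomial functions;
- a reduced crystallographic root system $R\subset\mathfrak a^*$, not necessarily spanning, with basis $\Pi$, Weyl group $W$ and longest element $w_0$;
- a finite group $\Gamma$ acting orthogonally on $\mathfrak a$ and preserving $\Pi$, with a 2-cocycle $\natural$;
- a function $k:R\to\mathbb R$ invariant under $W\Gamma=W\rtimes\Gamma$.

The graded Hecke algebra $\mathbb H^\circ=\bigoplus_{w\in W}St_w$ has relations $t_wt_{w'}=t_{ww'}$ and
$$t_{s_\alpha}f-s_\alpha(f)t_{s_\alpha}=k_\alpha(f-s_\alpha f)/\alpha\qquad(\alpha\in\Pi,\ f\in S).$$
Put $\mathbb H=\mathbb H^\circ\rtimes\mathbb C[\Gamma,\natural]$. A finite-dimensional module with $S$-weights in $\mathfrak a$ is *tempered* if its weights lie in $\mathfrak a^-=\sum_{\alpha\in\Pi}\mathbb R_{\le0}\alpha^\vee$.

**Fact 1.** *The category of finite length representations of $G$ with a given cuspidal support is equivalent to the category of finite-dimensional modules over some $\mathbb H$ with weights in one $W\Gamma$-orbit $\mathcal O\subset\mathfrak a$. Tempered objects correspond to tempered objects. The same holds for an affine Hecke algebra with positive parameters and a given central character.*

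For $G$ this is [So2, Theorems B and C]. For affine Hecke algebras it is Lusztig's reduction [Lu, §§8–9], in the form of [So1, §2] and [AMS, §2].

These equivalences preserve all Ext groups. Indeed, each ambient block is the module category of an algebra finite over a Noetherian centre. By the Artin–Rees lemma, its Ext groups between finite length objects are the Yoneda Ext groups of the finite length subcategory.

**Fact 2.** *Suppose that $\Gamma=1$ and $R$ spans $\mathfrak a^*$. Let $\delta$ be a discrete series module, that is, a simple module with all weights in $\sum_{\alpha\in\Pi}\mathbb R_{<0}\alpha^\vee$.*

*(i) Each weight $\lambda$ of $\delta$ is residual:*
$$\#\{\beta\in R:\beta(\lambda)=k_\beta\}-\#\{\beta\in R:\beta(\lambda)=0\}=r.$$

*(ii) $\operatorname{Ext}^n(\delta,V)=0$ for $n>0$ and all tempered $V$.*

Part (i) is [Op, Lemma 3.31], and part (ii) is in [OS1]. Both pass to graded Hecke algebras by Lusztig's reduction; see [OS2, §2]. A direct proof of (ii) is in [Ch1].

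## 3. A graded model

Fix $\mathbb H$ and $\mathcal O$. The model below is a generalized quiver Hecke algebra. The idea is due to Brundan–Kleshchev [BK] and Rouquier in type A; see [De], [Sa] and [Li] for other types. I prove what is needed.

For $\beta\in R$ and $\lambda\in\mathcal O$, put
$$n_\beta(\lambda)=\mathbf 1_{\beta(\lambda)=k_\beta}-\mathbf 1_{\beta(\lambda)=0},\qquad d(\lambda)=\sum_{\beta>0}n_\beta(\lambda),\qquad N=\sum_{\beta\in R}n_\beta(\lambda).$$
The integer $N$ does not depend on $\lambda$. Fact 2(i) says that $N=r$ for a discrete series.

Let $\hat S$ be the completion of $S$ at $0$, and let $F,\hat F$ be the fraction fields of $S,\hat S$. For each of these four rings $T$, put $T_{\mathcal O}=\bigoplus_{\lambda\in\mathcal O}Te_\lambda$. Here the $e_\lambda$ are orthogonal idempotents and $w(fe_\lambda)=w(f)e_{w\lambda}$.

In $F_{\mathcal O}\rtimes W$, give $fe_{w\lambda}w$ the degree
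$$2j+d(\lambda)-d(w\lambda)\tag{3}$$
when $f$ is a homogeneous rational function of ordinary degree $j$. Define
$$c_\beta=\sum_\lambda\beta^{n_\beta(\lambda)}e_\lambda,\qquad\psi_\alpha=c_\alpha\Big(s_\alpha-\sum_{\lambda:\ \alpha(\lambda)=0}e_\lambda\Big)\quad(\alpha\in\Pi).$$
Let $\psi_w$ be the product of the $\psi_\alpha$ along a chosen reduced word for $w$. Then $e_\lambda\psi_w=\psi_we_{w^{-1}\lambda}$ is homogeneous, and
$$\deg e_\lambda\psi_w=\sum_{\beta>0,\ w^{-1}\beta<0}\big(n_\beta(\lambda)+n_{-\beta}(\lambda)\big).\tag{4}$$
In particular $\psi_{w_0}$ has degree $N$.

Let $A^\circ$ be the graded algebra generated by $S_{\mathcal O}$ and the $\psi_\alpha$. Put $A=A^\circ\rtimes\mathbb C[\Gamma,\natural]$, with the elements $t_\gamma$ in degree $0$. Call a finite-dimensional $A$-module *nilpotent* if the linear functions in $S_{\mathcal O}$ act nilpotently.

**Lemma 1.** *(a) The $\psi_w$ form a left and a right $S_{\mathcal O}$-basis of $A^\circ$. Filter this basis by length. Modulo lower terms, $\psi_wf\equiv w(f)\psi_w$. Modulo terms of length less than $\ell(x)+\ell(y)$, the product $\psi_x\psi_y$ is a unit times $\psi_{xy}$ if the lengths add, and is $0$ otherwise.*

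*(b) Finite-dimensional $\mathbb H$-modules with weights in $\mathcal O$ are the same as nilpotent $A$-modules, and their Ext groups agree. The generalized $\lambda$-weight space of $M$ is $e_\lambda M$.*

*Proof.* Taylor expansion $f\mapsto\sum_\lambda f(\lambda+\cdot)e_\lambda$ identifies the completion of $\mathbb H^\circ$ at $\mathcal O$ with $\hat{\mathbb H}^\circ=\bigoplus_w\hat S_{\mathcal O}t_w$. This algebra embeds in $\hat F_{\mathcal O}\rtimes W$ by the usual formula
$$t_{s_\alpha}-1=\frac{\alpha-k_\alpha}{\alpha}(s_\alpha-1).$$
The expansion of $(\beta-k_\beta)/\beta$ is $c_\beta$ times a unit of $\hat S_{\mathcal O}$. Hence $\psi_\alpha\in\hat S_{\mathcal O}^\times t_{s_\alpha}+\hat S_{\mathcal O}$, and the assertions of (a) hold for $\hat{\mathbb H}^\circ$ over $\hat S_{\mathcal O}$.

By triangularity, the coefficients of a homogeneous element of $A^\circ$ with respect to the $e_\lambda\psi_w$ are homogeneous rational functions. They also lie in $\hat S$, so they are polynomials. This proves (a).

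It follows that the completion of $A$ at the augmentation ideal of its central subalgebra $S^{W\Gamma}$ is $\hat{\mathbb H}$. Flat base change from $A$ and from $\mathbb H$ gives (b). ∎

### Conventions

Graded modules are finitely generated. The shift $M\langle j\rangle$ raises degrees by $j$, and $\operatorname{gdim}M=\sum_j\dim M_j\,v^j$. Hom and Ext include all internal degrees.

The algebra $A$ is finite over the connected graded central subalgebra $S^{W\Gamma}$. So graded modules have projective covers and satisfy the Krull–Schmidt theorem. Each simple nilpotent module has a grading, unique up to shift.

The algebra $\mathbb H$ has a filtration with associated graded $S\rtimes\mathbb C[W\Gamma,\natural]$, so its global dimension is at most $r$. By Lemma 1(b), minimal graded resolutions over $A$ have length at most $r$.

By (3), every graded module is the direct sum of the two submodules
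$$M^\epsilon=\bigoplus_{j+d(\lambda)\equiv\epsilon}e_\lambda M_j,\qquad\epsilon\in\mathbb Z/2.\tag{5}$$
This decomposes the graded module category. In particular, an indecomposable $M$ has a parity $\epsilon(M)$.

### Two dualities

**Lemma 2.** *The algebra $A^\circ$ has a graded anti-automorphism $\iota$ fixing $S_{\mathcal O}$ and all $\psi_\alpha$. Every simple nilpotent $A^\circ$-module is isomorphic to its $\iota$-dual.*

*Proof.* Let $\iota_0$ be the anti-automorphism of $\hat F_{\mathcal O}\rtimes W$ that fixes functions and inverts $W$. Put $c=\prod_{\beta>0}c_\beta$ and $\iota=c\,\iota_0(\cdot)\,c^{-1}$. Since $c/s_\alpha(c)=c_\alpha/s_\alpha(c_\alpha)$, the map $\iota$ fixes $\psi_\alpha$. It is graded by (4).

Using $\prod_{\beta>0}(\beta-k_\beta)/\beta$ in place of $c$ gives the anti-automorphism $\bullet$ of $\mathbb H^\circ$ that fixes $S$ and the $t_{s_\alpha}$. On $\hat{\mathbb H}^\circ$, the maps $\iota$ and $\bullet$ differ by conjugation by a unit. It therefore suffices to show that every trace on $\mathbb H^\circ$ is $\bullet$-invariant.

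We use the spanning argument of Ciubotaru–He [CH]. In $S\rtimes W$ we have $[x,fw]=(x-wx)fw$ for linear $x$. So, modulo commutators, we may take $f$ to be a polynomial in $w$-fixed linear functions. After conjugation, the fixed space of $w$ is that of a standard parabolic subgroup $W_J$ containing $w$.

By induction on polynomial degree, $\mathbb H^\circ/[\mathbb H^\circ,\mathbb H^\circ]$ is thus spanned by elements $ft_w$ with $w\in W_J$ and $f\in S^{W_J}$. Such an $f$ commutes with $t_x$ for all $x\in W_J$. Also $w^{-1}$ is conjugate to $w$ in the Weyl group $W_J$. Hence $(ft_w)^\bullet=ft_{w^{-1}}$ is conjugate to $ft_w$. ∎

In particular $A^{\rm op}$ is an algebra of the same kind, with cocycle $\natural^{-1}$. So our results apply to right modules too.

The next lemma is a graded form of the duality in [Ch1]. For the Frobenius form in its proof, compare [Li].

**Lemma 3.** *Let $M$ be a finite-dimensional graded $A$-module. Then $\operatorname{Ext}^i_A(M,A)=0$ for $i\ne r$, and as graded vector spaces*
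$$\operatorname{Ext}^r_A(M,A)e_\lambda\cong(e_{w_0\lambda}M)^*\langle N-2r\rangle.$$
*If $M$ is simple, so is $\operatorname{Ext}^r_A(M,A)$.*

*Proof.* Let $\theta:A\to S_{\mathcal O}$ be the coefficient of $\psi_{w_0}$ in the left basis $\{\psi_wt_\gamma\}$. It has degree $-N$ and satisfies $\theta(bf)=\theta(b)w_0(f)$.

By Lemma 1(a), the matrix $\big(\theta(\psi_x\psi_{z^{-1}w_0})\big)_{x,z}$ is triangular for the length order, with units on the diagonal. Therefore $a\mapsto(b\mapsto\theta(ba))$ gives isomorphisms of left modules
$$Ae_\lambda\cong\operatorname{Hom}_{S_{\mathcal O}}(A,Se_{w_0\lambda})\langle N\rangle.$$
By adjunction,
$$\operatorname{Ext}_A^i(M,Ae_\lambda)\cong\operatorname{Ext}^i_S(e_{w_0\lambda}M,S)\langle N\rangle.$$
Local duality for the polynomial ring $S$ gives the formula.

The same holds for right modules. So $\operatorname{Ext}^r_A(-,A)$ is an exact duality between finite-dimensional graded left and right modules, and it preserves simplicity. ∎

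## 4. Positivity

Call a finite-dimensional graded module *balanced* if its graded dimension is invariant under $v\mapsto v^{-1}$. From now on, letters such as $L,\tau,\delta$ denote balanced simple modules.

Let $P_L$ be the projective cover of $L$. Let $[M:L]$ be the series whose coefficient of $v^j$ is the multiplicity of $L\langle j\rangle$ in $M$. The graded Cartan matrix is $C_{L,L'}(v)=[P_L:L']$.

**Proposition 4.** *Every graded simple $A$-module has a unique balanced shift. The restriction of a balanced simple module to $A^\circ$ is a direct sum of balanced simple modules. Moreover*
$$C_{L,L'}(v)\in\mathbf 1_{L=L'}+v\,\mathbb N[[v]].$$

The proof follows the method of [CG, §8.6] and [VV]. To handle unequal parameters it uses Antor's idea [An] of working in special characteristic. It needs neither finiteness of orbits nor pointwise purity.

*Proof.* In Steps 1–4 we assume that $\Gamma=1$ and that $R$ is irreducible and spans $\mathfrak a^*$.

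**Step 1: the varieties.** Let $\mathbf G$ be the simply connected simple group with root system $R$ over $\overline{\mathbb F}_p$, where $p=3$ in type $G_2$ and $p=2$ otherwise. Let $T$ be a maximal torus.

For each $W$-orbit $i$ of roots there is a $\mathbf G$-module $\mathfrak g_i$ whose nonzero weights are exactly the roots in that orbit, each with multiplicity one. In simply laced type, take the adjoint representation $\mathfrak g$. Otherwise, by a theorem of Hogeweij and Hiss (see [An, §1]), $\mathfrak g$ has a submodule $\mathfrak g_s$ whose nonzero weights are the short roots. Take $\mathfrak g_s$ and $\mathfrak g/\mathfrak g_s$.

Fix $\lambda_0\in\mathcal O$, and put
$$R_0=\{\beta:\beta(\lambda_0)=0\},\qquad R_1=\{\beta:\beta(\lambda_0)=k_\beta\}.$$
Let $G_0\supset T$ be the Levi subgroup with roots $R_0$. Its Weyl group is the stabilizer of $\lambda_0$. The space
$$U=\bigoplus_i\bigoplus_{\chi(\lambda_0)=k_i}(\mathfrak g_i)_\chi$$
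is a $G_0$-module whose set of nonzero weights is $R_1$.

For $x\in W$, put $R^x=x^{-1}R^+$. Let $B_x\subset G_0$ be the Borel subgroup with roots $R_0\cap R^x$. Let $U_x\subset U$ be the sum of the weight spaces for $R_1\cap R^x$; it is $B_x$-stable.

The smooth variety $\tilde U_\lambda=G_0\times^{B_x}U_x$ depends only on $\lambda=x\lambda_0$. It has dimension $d(\lambda)+|R_0|$ and is projective over $U$.

We use $l$-adic sheaves, with $l\ne p$, and fix $\overline{\mathbb Q}_l\cong\mathbb C$. Let $\mathcal L_\lambda$ be the direct image on $U$ of $\mathbb C_{\tilde U_\lambda}[\dim\tilde U_\lambda]$. Put
$$\mathcal L=\bigoplus_\lambda\mathcal L_\lambda,\qquad\mathcal E=\operatorname{Ext}^*_{G_0}(\mathcal L,\mathcal L).$$

**Step 2: $\operatorname{gdim}\mathcal E=\operatorname{gdim}A$.** By base change and duality, as in [CG, Lemma 8.6.1], $\operatorname{Ext}^j_{G_0}(\mathcal L_\lambda,\mathcal L_\mu)$ is the equivariant Borel–Moore homology of $\tilde U_\mu\times_U\tilde U_\lambda$ in degree $\dim\tilde U_\mu+\dim\tilde U_\lambda-j$.

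Fix $x$ with $x\lambda_0=\lambda$. The Bruhat decomposition stratifies this fibre product by the varieties
$$G_0\times^{B_y\cap B_x}(U_y\cap U_x),\qquad y\lambda_0=\mu.$$
The equivariant homology of each stratum is a shifted copy of $S$ lying in even degrees, so all connecting maps vanish. The fundamental class of the stratum contributes in Ext-degree
$$|R_1\cap(R^x\triangle R^y)|-|R_0\cap(R^x\triangle R^y)|,$$
where $\triangle$ denotes symmetric difference. By (4) this number is $\deg e_\mu\psi_{yx^{-1}}$. Now apply Lemma 1(a).

**Step 3: $\mathcal E\cong A$.** Identify $H^*_{G_0}(\tilde U_\lambda)=H^*_T(\mathrm{pt})=S$ with $Se_\lambda$ by $f\mapsto x(f)e_\lambda$. This does not depend on the choice of $x$.

Thus $\mathcal E$ acts on $H_{G_0}^*(U,\mathcal L)=S_{\mathcal O}$, where $e_\lambda$ has degree $-\dim\tilde U_\lambda$. The algebra $A$ also acts on $S_{\mathcal O}$, compatibly with this grading by (3). The action of $A$ is faithful, by linear independence of field automorphisms.

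We check that the image of $\mathcal E$ contains the generators of $A$. Multiplication by $Se_\lambda$ comes from cup product. For $\alpha\in\Pi$, put $y=s_\alpha x$ and $U'=U_x\cap U_y$.

- Suppose $\alpha(\lambda)\ne0$. Then $B_x=B_y$. Restrict from $\tilde U_\lambda$ to $G_0\times^{B_x}U'$, and push forward to $\tilde U_{s_\alpha\lambda}$. In our coordinates this is $s_\alpha$ followed by multiplication by the Euler class $\pm\alpha^{n_\alpha(s_\alpha\lambda)}$.
- Suppose $\alpha(\lambda)=0$. Then $U'$ is stable under the parabolic subgroup $B'$ generated by $B_x$ and $B_y$. Restrict to $G_0\times^{B_x}U'$, push and pull along its $\mathbb P^1$-fibration over $G_0\times^{B'}U'$, and push forward to $\tilde U_\lambda$. This gives $\pm\alpha^{-1}(s_\alpha-1)$ if $k_\alpha\ne0$, and $\pm(s_\alpha-1)$ if $k_\alpha=0$.

In both cases the operator is $\pm\psi_\alpha e_\lambda$. All the maps used are proper maps between smooth varieties over $U$, so the operator comes from $\mathcal E$.

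Hence the image of $\mathcal E$ contains $A$. By Step 2, the action gives an isomorphism $\mathcal E\cong A$.

**Step 4: the decomposition theorem.** We have
$$\mathcal L\cong\bigoplus_iL_i\otimes\mathcal I_i,$$
where the $\mathcal I_i$ are distinct simple equivariant perverse sheaves and the $L_i$ are balanced graded vector spaces. Indeed, the relative hard Lefschetz theorem [BBD, 5.4.10], for an equivariant ample class, gives the symmetry and splits $\mathcal L$ equivariantly into its perverse cohomology sheaves. These are semisimple by [BBD, 5.3.8], and remain so equivariantly because $G_0$ is connected.

The group $\operatorname{Ext}^n_{G_0}(\mathcal I_i,\mathcal I_j)$ vanishes for $n<0$ and has dimension $\mathbf 1_{i=j}$ for $n=0$. So the $L_i$ are the graded simple $\mathcal E$-modules up to shift, with projective covers $\operatorname{Ext}^*_{G_0}(\mathcal I_i,\mathcal L)$. Hence
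$$C_{L_i,L_j}(v)=\sum_n\dim\operatorname{Ext}^n_{G_0}(\mathcal I_i,\mathcal I_j)\,v^n,$$
which has the required form.

**Step 5: the general case.** The algebra $A^\circ$ is a product over the $W$-orbits in $\mathcal O$. Each factor is a tensor product of a polynomial ring and of algebras just treated. So the proposition holds for $A^\circ$.

A graded simple $A$-module equals $\sum_\gamma t_\gamma L^\circ$ for a graded simple $A^\circ$-submodule $L^\circ$. All the $t_\gamma L^\circ$ have the same graded dimension, which gives the first two assertions.

Take $L$ and $L^\circ$ balanced. The module $A\otimes_{A^\circ}L^\circ$ is semisimple by Maschke's argument, and it surjects onto $L$. Thus $P_L$ is a summand of $A\otimes_{A^\circ}P_{L^\circ}$, and $\operatorname{rad}P_L$ lies in $A\otimes_{A^\circ}\operatorname{rad}P_{L^\circ}$. All $A^\circ$-composition factors of the latter module are positive shifts of balanced simple modules. This gives the last assertion. ∎

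So $A$ is graded Morita equivalent to $\mathcal B=\operatorname{End}_A(\bigoplus_LP_L)^{\rm op}$, which is non-negatively graded with $\mathcal B_0$ semisimple. We will use the following consequence.

**(P)** *In the minimal resolution of a quotient of $P_L\langle i\rangle$, the $q$-th term is a sum of modules $P_{L'}\langle j\rangle$ with $j\ge i+q$.*

The same holds over graded quotient algebras of $A$, and for right modules. The projective cover of the balanced simple right module $L^*$ is $P_L^\vee=\operatorname{Hom}_A(P_L,A)$.

## 5. Linear resolutions

Call a graded module $M$ *linear* if the $q$-th term of its minimal resolution is a sum of modules $P_L\langle q\rangle$, for every $q$.

Call $M$ *$m$-perfect* if $\operatorname{Ext}^i_A(M,A)=0$ for $i\ne m$. Since $M$ has finite projective dimension, its minimal resolution then has length $m$. The dual of that resolution is the minimal resolution of $DM=\operatorname{Ext}^m_A(M,A)$. So $D$ is a duality between $m$-perfect left and right modules.

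The following argument is familiar from the theory of Artin–Schelter regular algebras.

**Lemma 5.** *Suppose that $M$ is an $m$-perfect quotient of some $P_L$, and that $DM$ is a quotient of some $P_{L'}^\vee\langle-m\rangle$. Then $M$ is linear.*

*Proof.* Suppose $P_{L''}\langle j\rangle$ occurs in position $q$ of the minimal resolution of $M$. By (P), $j\ge q$. Also $P_{L''}^\vee\langle-j\rangle$ occurs in position $m-q$ for $DM$. By (P) again, $-j\ge-m+(m-q)$. Hence $j=q$. ∎

**Corollary 6.** *If $N=r$, every balanced simple module is linear. That is, $\mathcal B$ is Koszul.*

*Proof.* By Lemma 3, $L$ is $r$-perfect and $DL$ is a balanced simple module shifted by $N-2r=-r$. Apply Lemma 5. ∎

Now let $N$ be arbitrary. Let $\bar A$ be the quotient of $A$ by the ideal generated by the $e_\lambda$ with $\lambda\notin\mathfrak a^-$. Its nilpotent modules are exactly the tempered ones. For tempered $\tau$, let
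$$\Delta_\tau=\bar A\otimes_AP_\tau$$
be its projective cover over $\bar A$. The next theorem is the main step.

**Theorem 7.** *Each $\Delta_\tau$ is linear as an $A$-module, and $\operatorname{Ext}^q_A(\Delta_\tau,V)=0$ for $q>0$ and all tempered $V$. If $\Delta_\tau$ is finite-dimensional, then $N=r$.*

*Proof.* **Step 1: a discrete series.** The *support* of $\mu\in\mathfrak a^-$ is the set of simple roots whose coroots occur in $\mu$. Choose a weight $\mu$ of $\tau$ whose support $J$ is minimal. Put
$$m=|J|,\qquad\mathfrak a_J=\mathbb RJ^\vee,\qquad e=\sum_{\lambda\in W_J\mu}e_\lambda.$$
Let $A_J$ be the algebra of §3 for $\mathfrak a_J$, the root system with basis $J$, the trivial group $\Gamma$, and the orbit $W_J\mu$.

We embed $A_J$ in $eAe$ using the orthogonal projection $\mathfrak a\to\mathfrak a_J$ and $\psi_\alpha\mapsto e\psi_\alpha$. This embedding is graded and commutes with $\iota$. Let $W^J$ be the set of minimal representatives for $W/W_J$. By Lemma 1(a),
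$$Ae=\bigoplus_{\gamma\in\Gamma,\ w\in W^J}t_\gamma\psi_w\big(\mathbb C[\mathfrak a_J^\perp]\otimes A_J\big).\tag{6}$$
So $Ae$ is a projective right $A_J$-module. Likewise $eA$ is a projective left $A_J$-module.

Let $\delta$ be the balanced shift of a graded simple $A_J$-submodule of $e\tau$. Its weights are weights of $\tau$ lying in $\mathfrak a_J$. By minimality they all have support $J$, so $\delta$ is a discrete series module. By Fact 2(i), the invariant $N_J$ of $A_J$ equals $m$.

**Step 2: induction.** Put $X=Ae\otimes_{A_J}\delta$. By (6), its weights have the form $\gamma w\lambda$ with $w\in W^J$ and $\lambda$ a weight of $\delta$. They lie in $\mathfrak a^-$ because $wJ\subset R^+$. So $X$ is an $\bar A$-module.

If $V$ is tempered, then $eV$ is a tempered $A_J$-module. Fact 2(ii) gives
$$\operatorname{Ext}^q_A(X,V)=\operatorname{Ext}^q_{A_J}(\delta,eV)=0\qquad(q>0).\tag{7}$$
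In particular $\operatorname{Ext}^1_{\bar A}(X,\sigma)=0$ for all simple tempered $\sigma$, so $X$ is projective over $\bar A$. Write
$$X\cong\bigoplus_\sigma u_\sigma(v)\Delta_\sigma,\qquad u_\sigma\in\mathbb N[v,v^{-1}],$$
where $v$ acts by the shift $\langle1\rangle$. The functor $\operatorname{Hom}_{A_J}(\delta,-)$ is exact on tempered modules, so
$$u_\sigma(v^{-1})=\operatorname{gdim}\operatorname{Hom}_A(X,\sigma)=[e\sigma:\delta].$$
Thus $u_\tau\ne0$, and (7) proves the asserted vanishing.

By Lemma 2, a balanced simple module over $A^\circ$ or $A_J$ is isomorphic to its graded $\iota$-dual. By Proposition 4, $\sigma|_{A^\circ}$ is therefore self-dual. Hence $e\sigma$ and $\delta$ are both self-dual over $A_J$, and
$$u_\sigma(v)=u_\sigma(v^{-1}).\tag{8}$$

**Step 3: the dual of $X$.** Projectivity of $Ae$ and $eA$ gives
$$\operatorname{Ext}^i_A(X,A)=\operatorname{Ext}^i_{A_J}(\delta,A_J)\otimes_{A_J}eA.$$
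Apply Lemma 3 to $A_J$, where $N_J-2m=-m$. It shows that $X$ is $m$-perfect and
$$DX\cong(\delta'\otimes_{A_J}eA)\langle-m\rangle.$$
Here $\delta'$ is a balanced simple right module. Its weights are obtained from those of $\delta$ by the longest element of $W_J$, so they lie in $\sum_{\alpha\in J}\mathbb R_{>0}\alpha^\vee$.

Fact 2(ii) remains true for right modules with all cones negated. To see this, use the anti-automorphism $\bullet$ and the automorphism $t_s\mapsto-t_s$, $f(x)\mapsto f(-x)$. So the argument of Step 2 applies to $\delta'$, with $-\mathfrak a^-$ in place of $\mathfrak a^-$. It gives
$$\delta'\otimes_{A_J}eA\cong\bigoplus_Lu'_L(v)\Delta'_L,\qquad u'_L(v)=u'_L(v^{-1}).\tag{9}$$
Here $L$ runs over the simple modules with weights in $-\mathfrak a^-$, and $\Delta'_L$ is the largest quotient of $P_L^\vee$ with weights in $-\mathfrak a^-$.

**Step 4: comparison.** When $u_\sigma\ne0$, the module $\Delta_\sigma$ is a shifted summand of $X$, so it is $m$-perfect. By duality, the corresponding $D\Delta_\sigma$ are indecomposable and pairwise non-isomorphic, even up to shift.

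Compare the two decompositions of $DX$ by the Krull–Schmidt theorem. For some $L$ and $j$ we get
$$D\Delta_\tau\cong\Delta'_L\langle j\rangle,\qquad v^ju_\tau(v^{-1})=v^{-m}u'_L(v).$$
The polynomials $u_\tau$ and $u'_L$ are nonzero, and they are symmetric by (8) and (9). Hence $j=-m$, and Lemma 5 shows that $\Delta_\tau$ is linear.

Finally, suppose $\Delta_\tau$ is finite-dimensional. Then it is also $r$-perfect by Lemma 3, so $m=r$. Thus $J=\Pi$ and $N=N_J=r$. ∎

## 6. Proofs of the main theorems

By Fact 1 and Lemma 1(b), we may work with $A$. Components of $V$ with another cuspidal support contribute zero to both sides of Theorem A(a).

Define $Q^q_{\tau,L}$ to be the multiplicity of $P_L\langle q\rangle$ in the $q$-th term of the minimal resolution of $\Delta_\tau$. By Theorem 7,
$$Q_{\tau,\sigma}(v)=\mathbf 1_{\tau=\sigma}\qquad\text{for tempered }\sigma.\tag{10}$$

### 6.1 Proof of Theorem A(a)

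For a nilpotent module $M$, put $Y_M=M^*\otimes_A^{\mathbf L}\bar A$. This is a bounded complex of right $\bar A$-modules with finite-dimensional nilpotent homology. For tempered $V$,
$$\operatorname{Ext}^n_A(V,M)^*\cong\operatorname{Tor}_n^A(M^*,V)\cong H_n(Y_M\otimes^{\mathbf L}_{\bar A}V).\tag{11}$$

Take $M=L$. Work in the derived category of graded right $\bar A$-modules, and put $H_q=H_q(Y_L)$. Since $\Delta_\tau$ is projective over $\bar A$,
$$H_q\otimes_{\bar A}\Delta_\tau=\operatorname{Tor}_q^A(L^*,\Delta_\tau).$$
By linearity, this space has dimension $Q^q_{\tau,L}$ and lies in internal degree $q$. So the composition factors of $H_q$ are the modules $\tau^*\langle q\rangle$, with multiplicities $Q^q_{\tau,L}$.

By (P) over $\bar A$, the degree-preserving Ext groups satisfy
$$\operatorname{ext}^n_{\bar A}(\sigma^*\langle i\rangle,\tau^*\langle j\rangle)=0\qquad\text{if }j-i<n.\tag{12}$$
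Taking $n=1$ and $i=j$ shows that $H_q$ is semisimple.

Next we show by descending induction on $q$ that the truncation $Y_{\ge q}$ of $Y_L$ is the direct sum of its shifted homology modules. Consider the triangle
$$Y_{>q}\to Y_{\ge q}\to H_q[q]\to Y_{>q}[1].$$
By the induction hypothesis, the last map lies in $\bigoplus_{p>q}\operatorname{ext}_{\bar A}^{p-q+1}(H_q,H_p)$. This group vanishes by (12), because $p-q<p-q+1$. So the triangle splits, and
$$Y_L\cong\bigoplus_{\tau,q}\big(\tau^*\langle q\rangle[q]\big)^{\oplus Q^q_{\tau,L}}.$$
In particular $Y_\tau\cong\tau^*$ by (10). Forget the grading and substitute both formulas in (11). This proves (a). ∎

### 6.2 The matrix $K(v)$ and Theorem A(b)

We construct graded versions of the costandard modules of the Langlands classification, following the usual argument [Ev].

Let $\lambda^+$ be the point of the dominant cone nearest to $\lambda$. The dominant cone is polar to $\mathfrak a^-$. So $\lambda-\lambda^+$ lies in $\mathfrak a^-$ and is orthogonal to $\lambda^+$, and $\|\lambda^+\|=\operatorname{dist}(\lambda,\mathfrak a^-)$.

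For each $L$, choose a weight $\lambda$ that maximizes $\|\lambda^+\|$, and call the maximum $h(L)$. Put
$$\nu=\lambda^+,\qquad J=\{\alpha\in\Pi:\alpha(\nu)=0\},\qquad\mathcal O'=W_J\Gamma_\nu\lambda,\qquad e=\sum_{\mu\in\mathcal O'}e_\mu,$$
where $\Gamma_\nu$ is the stabilizer of $\nu$. Let $A'\subset eAe$ be generated by $eS_{\mathcal O}$, the $e\psi_\alpha$ with $\alpha\in J$, and the $et_\gamma$ with $\gamma\in\Gamma_\nu$. Choose a graded simple quotient $L_0$ of the $A'$-module $eL$, and define
$$\nabla_L=\operatorname{Hom}_{A'}(eA,L_0),\qquad K_{L,L'}(v)=[\nabla_L:L'](v^{-1}).$$
Adjunction gives $L\subset\nabla_L$. If $L$ is tempered, then $\nu=0$ and $\nabla_L=L$.

*The matrix $K$ is unitriangular.* Every $\mu\in\mathcal O'$ satisfies $(\mu,\nu)=\|\nu\|^2$. If $\mu$ is a weight of $L_0$, then maximality gives
$$\|\nu\|^2\le(\mu^+,\nu)\le\|\mu^+\|\,\|\nu\|\le\|\nu\|^2.$$
Hence $\mu^+=\nu$ and $\mu-\nu\in\sum_{\alpha\in J}\mathbb R_{\le0}\alpha^\vee$.

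By Lemma 1(a), $eA$ is projective over $A'$, and the weights of $\nabla_L$, with multiplicity, are the $\gamma w\mu$ with $\gamma\in\Gamma/\Gamma_\nu$, $w\in W^J$ and $\mu$ a weight of $L_0$. Those with $w=1$ already occur in $L$ with full multiplicity. For $w\ne1$, the vector $w\nu$ is not dominant and $w\mu\in w\nu+\mathfrak a^-$. Therefore
$$\|(w\mu)^+\|\le\|(w\nu)^+\|<\|\nu\|.$$
So every composition factor $L'$ of $\nabla_L/L$ has $h(L')<h(L)$.

*The inversion formula.* If $L$ is not tempered, then $(\mu,\nu)>0$ on $\mathcal O'$, so $\mathcal O'$ misses $\mathfrak a^-$. Thus $e\Delta_\tau=0$ and
$$\operatorname{Ext}^*_A(\Delta_\tau,\nabla_L)=\operatorname{Ext}^*_{A'}(e\Delta_\tau,L_0)=0.$$
Together with (10), this shows that the graded Euler characteristic of $\operatorname{Ext}^*_A(\Delta_\tau,\nabla_L)$ is $\mathbf 1_{L=\tau}$ for every $L$.

By linearity, the graded Euler characteristic of $\operatorname{Ext}^*_A(\Delta_\tau,L'\langle j\rangle)$ is $v^jQ_{\tau,L'}(-v^{-1})$. Sum over the composition factors of $\nabla_L$ and replace $v$ by $v^{-1}$. This gives
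$$\sum_{L'}K_{L,L'}(v)\,Q_{\tau,L'}(-v)=\mathbf 1_{L=\tau},$$
which is (b). ∎

### 6.3 Proof of Theorem A(c)

By (5), $Q^q_{\tau,L}\ne0$ forces $q\equiv\epsilon(\tau)+\epsilon(L)\pmod 2$. This is the parity assertion.

On nilpotent modules, consider the additive function
$$\chi_\tau(M)=\sum_q(-1)^q\dim\operatorname{Tor}^A_q(M^*,\Delta_\tau).$$
We have $\chi_\tau(L)=Q_{\tau,L}(-1)$. By (10), it remains to prove that $\chi_\tau$ vanishes on each non-tempered standard representation.

Suppose that $\operatorname{Ext}^*(V,M)=0$ for all tempered $V$. We claim that $Y_M=0$. Otherwise let $H_q$ be its lowest nonzero homology module, and take $V=H_q^*$. Then (11) gives
$$\operatorname{Ext}^q(V,M)^*=H_q\otimes_{\bar A}H_q^*\ne0,$$
a contradiction. So $\chi_\tau(M)=0$ for every such $M$.

A non-tempered standard representation of $G$ has the form $I_P^G(\sigma\otimes\nu)$. Here $\sigma$ is irreducible tempered, and $\nu\ne0$ is real and strictly $P$-dominant. It has the same composition factors as $M=I_{\bar P}^G(\sigma\otimes\nu)$, where $\bar P$ is opposite to $P$. By Frobenius reciprocity,
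$$\operatorname{Ext}^*(V,M)=\operatorname{Ext}^*(r_{\bar P}V,\sigma\otimes\nu).$$
If $V$ is tempered, Casselman's criterion says that the real parts of the central exponents of $r_{\bar P}V$ pair non-positively with $\nu$. They therefore differ from $\nu$, and these Ext groups vanish. Hence $\chi_\tau(M)=0$.

For an affine Hecke algebra $\mathcal H$, replace the standard module $\mathcal H\otimes_{\mathcal H^P}\sigma_t$ by $M=\operatorname{Hom}_{\mathcal H^P}(\mathcal H,\sigma_t)$. For generic twists $t$ the two are isomorphic, by Lusztig's first reduction theorem. Their characters are regular in $t$, so they have the same composition factors for all $t$. The same adjunction and central character argument now applies. ∎

### 6.4 Proof of Theorem B

Let $\tau$ be the simple $A$-module corresponding to the given discrete series representation. In (1) we have $E_\xi=0$, so $\operatorname{Ext}^1(\tau,\sigma)=0$ for all tempered $\sigma$. Hence $\Delta_\tau=\tau$.

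Theorem 7 now gives $N=r$, and Corollary 6 shows that $\mathcal B$ is Koszul. This proves (a).

The $n$-th term of the minimal resolution of $L$ is therefore
$$\bigoplus_{L'}P_{L'}\langle n\rangle^{\oplus\dim\operatorname{Ext}^n(L,L')}.$$
Taking graded multiplicities of $L''$ in this resolution gives
$$\sum_{n,L'}(-v)^n\dim\operatorname{Ext}^n(L,L')\,C_{L',L''}(v)=\mathbf 1_{L=L''}.$$
This is (b).

By (5), a nonzero term has $n\equiv\epsilon(L)+\epsilon(L')\pmod2$. This proves (c). ∎

The discrete series hypothesis in Theorem B cannot simply be dropped. An irreducible principal series representation $L$ of $SL_2$ has $EP(L,L)=0$, although $\operatorname{Hom}(L,L)\ne0$.
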